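\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newcommand{\Com}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\J}{\mathcal J}
\newcommand{\Hm}{\mathcal H}
\newcommand{\B}{\mathcal B}
\newcommand{\T}{\mathcal T}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}

\begin{document}

\title[Exact Hausdorff measure]{Exact Hausdorff measure of escaping and Julia sets for bounded type functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exact Hausdorff gauge of the escaping set for bounded type entire functions of finite order whose tracts have an asymptotic density. For exponential maps it is $t^22^{\log^*(1/t)}$. If the function is hyperbolic, the resulting measure is positive and locally finite on the whole Julia set. This determines the size of the Hausdorff measure for every other gauge function. For Lebesgue measure we need no assumption on growth or density: the escaping set of a bounded type function has positive area if and only if an explicit random walk on the positive reals survives with positive probability.
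\end{abstract}

\maketitle

\section{Main results and outline}
\subsection{Introduction and main results}

The \emph{Julia set} $\J(f)$ of a transcendental entire function $f$ consists of the points near which the iterates $f^n$ fail to be normal. The \emph{escaping set} $I(f)$ consists of the points whose orbits tend to $\infty$. We write $S(f)$ for the closure of the set of critical and finite asymptotic values, and $\B$ for the class of functions of \emph{bounded type}, those for which $S(f)$ is bounded. For $f\in\B$ we have $I(f)\subset\J(f)$ \cite{EL}. A function $f\in\B$ is \emph{hyperbolic} if every point of $S(f)$ lies in the basin of an attracting cycle. The \emph{order} of $f$ is
\[
\rho=\limsup_{r\to\infty}\frac{\log\log\max_{|z|=r}|f(z)|}{\log r}.
\]
A \emph{gauge function} is an increasing, right continuous function $h$ on some interval $[0,\eps)$ with $h(0)=0$. We denote the associated Hausdorff measure by $\Hm^h$, and call $h$ \emph{exact} for a set if the $\Hm^h$-measure of that set is positive and $\sigma$-finite.

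McMullen \cite{McM} proved that the Julia set of $E_\lambda(z)=\lambda e^z$ has Hausdorff dimension $2$, although its area is zero when $E_\lambda$ is hyperbolic. He also noted that its measure is infinite for the gauge $t^2\log\cdots\log(1/t)$, with any number of logarithms. The dimension is $2$ for all $f\in\B$ of finite order \cite{Ba,Sch}. The true size of these sets is therefore a question about gauge functions extremely close to $t^2$.

Peter \cite{P1,P2} introduced a suitable scale. For $0<\lambda<1/e$, let $\beta_\lambda$ be the real repelling fixed point of $E_\lambda$, and let $\Phi_\lambda$ be the inverse of its linearizer, so that $\Phi_\lambda(E_\lambda(x))=\beta_\lambda\Phi_\lambda(x)$. Put $h_{\lambda,\gamma}(t)=t^2\Phi_\lambda(1/t)^\gamma$. In \cite{P1} it is shown that the $\Hm^{h_{\lambda,\gamma}}$-measure of the Julia set of a hyperbolic exponential map is zero for $\gamma$ below a critical value and infinite above it. In \cite{P2} it is shown that $\Hm^{h_{\lambda,\gamma}}(I(f))=\infty$ for $f\in\B$ of order $\rho$ once $\beta_\lambda^\gamma$ exceeds a constant multiple of $\rho$, and that Mittag-Leffler functions make this sharp up to the constant. Related estimates appear in \cite{BP,BW,Ding}; see also the survey \cite[Section 9]{BR}.

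These results do not decide whether an exact gauge exists, even for exponential maps. Urba\'nski and Zdunik \cite{UZ} found one for the non-escaping part of the Julia set of a hyperbolic exponential map, but that part has dimension less than $2$. We show that the escaping set and the whole Julia set have an exact gauge, and we compute it from the width of the tracts.

Put $e_0=1$ and $e_{k+1}=\exp(e_k)$, and write $\log^*r=k$ if $e_k\le r<e_{k+1}$. For measurable $A\subset\Com$ and $r>1$ let
\[
\dens(A,r)=\frac1{2\pi\sqrt{\log r}}\iint_{A\cap\{r\le|z|\le r\exp\sqrt{\log r}\}}\frac{dx\,dy}{|z|^2}.
\]
This is an average of the proportions of circles that lie in $A$.

\begin{defi}\label{def}
Let $(\theta_k)_{k\ge1}$ be a sequence in $(0,1]$ with positive infimum. We say that $f$ has \emph{tract density} $(\theta_k)$ if there are $R,\alpha>0$ and a summable positive sequence $(\eta_k)$ such that, for large $k$ and $e_k\le r\le e_{k+1}$,
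\begin{equation}\label{hyp}
\begin{aligned}
\dens(\{z:|f(z)|>\exp(|z|^\alpha)\},r)&\ge\theta_k-\eta_k,\\
\dens(\{z:|f(z)|>R\},r)&\le\theta_k+\eta_k .
\end{aligned}
\end{equation}
\end{defi}

The rate required here is very weak. If both densities are $\theta+O((\log^*r)^{-2})$ with $\theta>0$, then we may take $\theta_k\equiv\theta$. The classical asymptotic formulas give
\begin{itemize}
\item $\theta=1/2$ for all exponential maps, and more generally for $c+\int_0^zp(t)e^{q(t)}dt$ with polynomials $p\not\equiv0$ and $q$ non-constant;
\item $\theta=1/(2\rho)$ for multiples of the Mittag-Leffler function of order $\rho>1/2$, which are the examples in \cite{P2};
\item $\theta=1$ for $\sin(az+b)$.
\end{itemize}

Given $(\theta_k)$, define $G(s)=1$ for $s\le1$ and
\[
G(e_k)=\frac1{\theta_1\theta_2\cdots\theta_k},
\]
and let $\log G$ be an affine function of $\log s$ on each interval $[e_k,e_{k+1}]$. Our gauge is
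\begin{equation}\label{gauge}
h(t)=t^2G(1/t).
\end{equation}
The slopes of the affine pieces tend to $0$. Hence $h$ is increasing near $0$, and $h(ct)/h(t)\to c^2$ as $t\to0$ for each $c>0$. If $\theta_k\equiv\theta$, then $h(t)$ is comparable to $t^2\theta^{-\log^*(1/t)}$, and also to $h_{\lambda,\gamma}(t)$ with $\beta_\lambda^\gamma=1/\theta$ (see Lemma \ref{tower}). For an arbitrary gauge function $\tilde h$ put
\[
L(\tilde h)=\liminf_{t\to0}\frac{\tilde h(t)}{h(t)}.
\]

\begin{theo}\label{main1}
Let $f\in\B$ have finite order and tract density $(\theta_k)$. Then $I(f)$ has $\sigma$-finite $\Hm^h$-measure, and $\Hm^h(I(f)\cap U)>0$ for every open set $U$ that meets $\J(f)$. For every gauge function $\tilde h$, the $\Hm^{\tilde h}$-measure of $I(f)$ is
\[
\begin{cases}
\text{zero}&\text{if }L(\tilde h)=0,\\
\text{positive and $\sigma$-finite}&\text{if }0<L(\tilde h)<\infty,\\
\text{not $\sigma$-finite}&\text{if }L(\tilde h)=\infty.
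\end{cases}
\]
\end{theo}

\begin{theo}\label{main2}
Suppose in addition that $f$ is hyperbolic, and let $U$ be a bounded open set that meets $\J(f)$. Then
\[
0<\Hm^h(\J(f)\cap U)<\infty\quad\text{and}\quad\Hm^h(\J(f)\setminus I(f))=0.
\]
There are $c,C>0$ with $cL(\tilde h)\le\Hm^{\tilde h}(\J(f)\cap U)\le CL(\tilde h)$ for all gauge functions $\tilde h$. For small $\eps$, the $\eps$-neighbourhood of $\J(f)\cap U$ has area comparable to $1/G(1/\eps)$.
\end{theo}

In particular, we settle the critical case of \cite{P1}.

\begin{coro}
Let $\beta_\lambda^\gamma=2$. Then $h_{\lambda,\gamma}$ is an exact gauge for $I(E_\mu)$ for every $\mu\ne0$. If $E_\mu$ has an attracting cycle, then $\Hm^{h_{\lambda,\gamma}}$ is positive and locally finite on $\J(E_\mu)$.
\end{coro}

The same holds for the Mittag-Leffler examples of \cite{P2}, with $\beta_\lambda^\gamma=2\rho$. Since $h(ct)/h(t)\to c^2$, we have $\Hm^h(f(A))=\int_A|f'|^2d\Hm^h$ whenever $f$ is injective on the Borel set $A$. So Theorem \ref{main2} provides a locally finite conformal measure of exponent $2$ on the Julia set, even when this set has zero area.

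Taking $\tilde h(t)=t^2$ in Theorem \ref{main1}, we see that $I(f)$ has positive area if and only if $\sum(1-\theta_k)<\infty$. Sufficient conditions for positive area, or for zero area, are given in \cite{McM,EL,AB,Be,Cui}. Our last result is a necessary and sufficient condition that applies to every function in $\B$, of finite or infinite order.

\begin{theo}\label{main3}
Let $f\in\B$. Choose $\lambda\neq0$ so small that $\tilde f=\lambda f$ satisfies $S(\tilde f)\subset\{|w|<1\}$ and $|\tilde f(z)|<1$ for $|z|\le e$. Let $\tau_0,\tau_1,\ldots$ be independent and uniformly distributed in $[0,2\pi]$, and put
\[
r_{n+1}=\big|\tilde f(r_ne^{i\tau_n})\big|.
\]
Then $I(f)$ has positive area if and only if, for some $r_0>1$, the probability that $r_n>1$ for all $n$ is positive.
\end{theo}

Thus the answer depends only on how $|f|$ is distributed on circles about $0$. Treating the arguments of the iterates as random is the heuristic behind the results of McMullen and of Eremenko and Lyubich. Theorem \ref{main3} says that it always gives the right answer. For other gauges we do use Definition \ref{def}, and we do not know whether an exact gauge exists without it.

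The lower bound in Theorem \ref{main1} uses McMullen's nested construction, as do \cite{P1,P2}. The difficulty is that no fixed factor may be lost per iteration, and that the upper bound must also cover orbits which slow down infinitely often. We cut each orbit into runs of fast growth. The errors along a run are summable, and the interruptions form a convergent geometric series. Theorem \ref{main3} rests on a different observation: the densities that arise from area under iteration are sums of squared moduli of holomorphic functions, and so are nearly rotation invariant.

Section 2 fixes notation and describes the boxes on which we work. Sections 3 and 4 contain the lower and upper estimates for Theorems \ref{main1} and \ref{main2}. Theorem \ref{main3} is proved in Section 5.

\section{Notations and preliminaries}

\subsection{Notations}

We write $D(z,r)$ for an open disk, $|A|$ for the area of $A$, and $N(A,\eps)$ for the least number of disks of radius $\eps$ needed to cover $A$. A set $A$ has \emph{bounded content} if $N(A,\eps)=O(1/h(\eps))$ as $\eps\to0$. Lipschitz maps preserve this property. It implies
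\begin{equation}\label{content}
\Hm^{\tilde h}(A)\le\liminf_{\eps\to0}\tilde h(\eps)N(A,\eps/2)\le C_AL(\tilde h)
\end{equation}
for every gauge function $\tilde h$.

Until the end of Section 4, $f$ is as in Theorem \ref{main1}, and we may assume $\alpha\le1$. We write $a\lesssim b$ for $a\le Cb$. Unless stated otherwise, constants depend only on $f$ and the data in Definition \ref{def}. In particular, they do not depend on the large parameter $X$ introduced below.

For $x\ge1$ let $\kappa(x)=\log^*(e^x)$, that is, $e_{\kappa(x)-1}\le x<e_{\kappa(x)}$. Taking $r=e_{k+1}$ in \eqref{hyp} gives $|\theta_{k+1}-\theta_k|\le\eta_k+\eta_{k+1}$ for large $k$. We can therefore enlarge $(\eta_k)$, keeping it summable, so that the following holds for large $x$:
\begin{equation}\label{shift}
\text{if }|\kappa(x)-k|\le1,\text{ then \eqref{hyp} holds with }r=e^x,\text{ and }x^{-1/2}\le\eta_k.
\end{equation}

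\subsection{Preliminaries}
\subsubsection{The logarithmic transform}

We recall the construction of \cite[Section 2]{EL}. Choose $a>0$ with $e^a\ge R$ and $S(f)\cup\{f(0)\}\subset D(0,e^a)$. Put
\[
u(z)=\log|f(e^z)|,\qquad\T=\{u>a\},\qquad H=\{\Re w>a\}.
\]
There is a holomorphic map $F:\T\to H$ with $\exp\circ F=f\circ\exp$ that maps each component of $\T$ conformally onto $H$. Its inverse branches $\varphi:H\to\T$ satisfy
\begin{equation}\label{EL}
|\varphi'(w)|\le\frac{4\pi}{\Re w-a}.
\end{equation}
Since $f$ has order $\rho$, we have $u(z)\le e^{(\rho+1)\Re z}$ for large $\Re z$. We put $K=2\rho+3$.

\subsubsection{Boxes, cells and distortion}

Let $X$ be large. Put $\xi_0=X$, $\xi_{j+1}=\xi_j+\sqrt{\xi_j}$ and $\ell_j=2\pi\lceil\sqrt{\xi_j}\,\rceil$. The \emph{boxes}
\[
Q=\{\xi_j\le\Re z\le\xi_{j+1},\ m\ell_j\le\Im z\le(m+1)\ell_j\},\qquad j\ge0,\ m\in\mathbb Z,
\]
tile the half-plane $\{\Re z\ge X\}$. For such a box let $x(Q)=\xi_j$, let $Q^*$ be its closed $1$-neighbourhood, and let $D_Q$ be the concentric disk of radius $x(Q)/2$. By \eqref{EL}, $|\varphi'|\le16\pi/x(Q)$ on $D_Q$. Hence $\diam\varphi(D_Q)\le16\pi$ and $\diam\varphi(Q)\le1$.

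A \emph{successor} of $Q$ is a pair $(\varphi,Q')$, consisting of an inverse branch and a box, with $\varphi(Q')\cap Q\ne\emptyset$. It is \emph{fast} if $x(Q')\ge e^{\alpha x(Q)/2}$. The sets $\varphi(Q')$ belonging to different successors have disjoint interiors and lie in $Q^*\cap\T$.

\begin{lemm}\label{boxes}
Let $Q$ be a box, $x=x(Q)$ and $|\kappa(x)-k|\le1$.
\begin{enumerate}
\item[(a)] $Q$ has at most $e^{Kx}$ successors, and each satisfies $x(Q')\le e^{Kx}$.
\item[(b)] The sum of $|\varphi(Q')|$ over all successors is at most $\theta_k(1+C\eta_k)|Q|$.
\item[(c)] The sum over the fast successors with $\varphi(Q')\subset Q$ is at least $\theta_k(1-C\eta_k)|Q|$.
\item[(d)] The sum over the successors that are not fast is at most $C\eta_k|Q|$.
\end{enumerate}
\end{lemm}

\begin{proof}
The bound for $x(Q')$ follows from the growth of $u$. The function $u_+=\max\{u-a,0\}$ is subharmonic and locally Lipschitz, and $|\nabla u_+|=|F'|$ on $\T$. Each successor contributes $|Q'|\ge1$ to $\int_{Q^*}|\nabla u_+|^2$. By Caccioppoli's inequality, this integral is at most $C|Q|$ times the maximum of $u_+^2$ on the $2$-neighbourhood of $Q$. It is thus at most $e^{Kx}$, which proves (a).

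The height of $Q$ is a multiple of $2\pi$. So \eqref{shift} shows that $\T$ occupies a proportion at most $\theta_k+\eta_k$ of $Q$, and that $\{u(z)>e^{\alpha\Re z}\}$ occupies a proportion at least $\theta_k-\eta_k$. The $1$-neighbourhood of $\partial Q$ has area $O(x^{-1/2})|Q|$. This gives (b). If $z\in Q$, $\dist(z,\partial Q)>1$ and $u(z)>e^{\alpha\Re z}$, then $z\in\varphi(Q')\subset Q$ for a fast successor. This gives (c), and (d) follows by subtraction.
\end{proof}

Fix a box $Q_0$. A \emph{cell} of generation $n$ is a sequence
\[
c=(Q_0;\varphi_1,Q_1;\ldots;\varphi_n,Q_n)
\]
in which $(\varphi_j,Q_j)$ is a successor of $Q_{j-1}$ for each $j$. Appending a successor of $Q_n$ gives a \emph{child} of $c$. The cells thus form a tree with root $Q_0$. Since $\varphi_j(D_{Q_j})\subset D_{Q_{j-1}}$, the map $\psi_c=\varphi_1\circ\cdots\circ\varphi_n$ is univalent on $D_{Q_n}$. We also write $c$ for the set $\psi_c(Q_n)$, and put $x(c)=x(Q_n)$.

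By Koebe's distortion theorem, $|\psi_c'|$ varies on $Q_n^*$ by a factor of at most $1+O(x(c)^{-1/2})$. Hence the child $c'$ given by $(\varphi,Q')$ satisfies
\begin{equation}\label{dist}
\frac{|c'|}{|c|}=\big(1+O(x(c)^{-1/2})\big)\frac{|\varphi(Q')|}{|Q_n|}.
\end{equation}
From the distortion bound and from $|\varphi_j'|\le16\pi/x(Q_j)\le1/2$ we also get
\begin{equation}\label{diam}
\diam c\lesssim|c|^{1/2},\qquad\diam c\lesssim2^{-n}x(c)^{-1/2}\quad\text{if }n\ge1.
\end{equation}

\subsection{Two results for $G$ and $\kappa$}

\begin{lemm}\label{G}
For $s,t\ge1$ we have $G(e^s)\lesssim G(s)$ and
\[
G(st)\lesssim\max\{G(s),G(t)\}\lesssim tG(s).
\]
\end{lemm}

\begin{proof}
The first inequality holds because $\inf\theta_k>0$. The others follow from it, from $st\le\exp\max\{s,t\}$ and from $G(t)\lesssim t$.
\end{proof}

\begin{lemm}\label{tower}
Let $0<b\le1\le K$. If $x_0$ is sufficiently large and $e^{bx_j}\le x_{j+1}\le e^{Kx_j}$ for $0\le j<n$, then $|\kappa(x_n)-\kappa(x_0)-n|\le1$.
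\end{lemm}

\begin{proof}
The numbers $y_j=(K+1)x_j$ satisfy $y_{j+1}\le e^{y_j}$, so $x_n\le\exp^n(y_0)\le\exp^n(e^{x_0})$. The numbers $y_j=bx_j/2$ satisfy $y_{j+1}\ge e^{y_j}$, so $x_n\ge\exp^n(y_0)\ge\exp^n(\log x_0)$. Now use $\kappa(e^x)=\kappa(x)+1$.
\end{proof}

By Lemma \ref{boxes}(a), this applies to any sequence of fast successors.

\section{The estimate from below}

\subsection{Preparations}

\begin{lemm}\label{lower}
Every box $Q_0$ contains a compact set $Z$ with $\Hm^h(Z)>0$ on which $\Re F^n\to\infty$.
\end{lemm}

\begin{proof}
Put $k=\kappa(x(Q_0))$. Let $\mathcal A_j$ be the family of cells of generation $j$ built only from the successors in Lemma \ref{boxes}(c). These families are finite and nested, and the members of each have disjoint interiors. Put
\[
Z=\bigcap_j\bigcup_{c\in\mathcal A_j}c.
\]
By Lemma \ref{tower}, $|\kappa(x(c))-k-j|\le1$ for $c\in\mathcal A_j$. Hence $\Re F^j\ge e_{k+j-2}$ on $Z$.

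By Lemma \ref{boxes}(c) and \eqref{dist}, the members of $\mathcal A_{j+1}$ fill a proportion at least $\theta_{k+j}(1-C\eta_{k+j})$ of each $c\in\mathcal A_j$. Give $Q_0$ mass $1$, and divide the mass of each $c\in\mathcal A_j$ among its children in $\mathcal A_{j+1}$ in proportion to their areas. Since $\sum\eta_k<\infty$, the mass of $c\in\mathcal A_j$ is at most
\[
\frac{|c|}{|Q_0|}\prod_{i=k}^{k+j-1}\frac1{\theta_i(1-C\eta_i)}\lesssim|c|\,G(e_{k+j}).
\]
In the weak limit we obtain a probability measure $\mu$ on $Z$.

Let $r$ be small, put $m=\log^*(1/r)$, and define $j$ by $k+j=m+4$. By \eqref{diam}, the cells of $\mathcal A_j$ have diameter at most $Ce_{m+2}^{-1/2}\le r$. Those that meet a disk $D(z,r)$ therefore have total area at most $4\pi r^2$. So
\[
\mu(D(z,r))\lesssim r^2G(e_{m+4})\lesssim h(r).
\]
The mass distribution principle gives $\Hm^h(Z)>0$.
\end{proof}

\subsection{Proof of the lower bound in Theorem \ref{main1}}

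Locally Lipschitz maps preserve $\Hm^h$-null sets, and $\exp$ is locally bilipschitz. So $\exp Z$ is a subset of $I(f)$ of positive measure. Let $U$ be open and meet $\J(f)$. By Montel's theorem, the sets $f^n(U)$ together omit at most one point. Hence the sets $f^n(U\cap I(f))$ cover $\exp Z$ except for at most one point. It follows that $\Hm^h(U\cap I(f))>0$.

\section{The estimate from above}

\subsection{Weights and coverings}

For a cell $c$ define
\[
\sigma(c)=\max\{|c|^{-1/2},x(c)\}\quad\text{and}\quad\omega(c)=|c|\,G(\sigma(c)).
\]
An \emph{antichain} is a set of cells none of which is an ancestor of another. The following lemma is the main estimate.

\begin{lemm}\label{weights}
If $X$ is sufficiently large, then
\[
\sum_{c\in\mathcal A}\omega(c)\lesssim\omega(Q_0)\ \text{ for every antichain }\mathcal A,\qquad\sum_{\text{all cells }c}\frac{\omega(c)}{\sqrt{x(c)}}\lesssim\omega(Q_0).
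\]
\end{lemm}

\begin{proof}
Let $c$ be a cell with last box $Q$, and put $x=x(c)$. A child $c'$ given by $(\varphi,Q')$ is called \emph{tiny} if $|\varphi(Q')|<e^{-4Kx}$. It is \emph{regular} if it is fast and not tiny, and \emph{exceptional} otherwise.

\emph{Step 1: exceptional children.} If $c'$ is not tiny, then \eqref{dist} and Lemma \ref{boxes}(a) give
\begin{equation}\label{grow}
\sigma(c')\le\sigma(c)e^{3Kx}.
\end{equation}
As $x\le\sigma(c)$, Lemma \ref{G} shows that $G(\sigma(c'))\lesssim G(\sigma(c))$ in this case.

If $c'$ is tiny, put $t=(|c|/|c'|)^{1/2}$. Then $t\ge e^{2Kx}$ and $\sigma(c')\le t\sigma(c)$. So Lemma \ref{G} gives $\omega(c')\lesssim\omega(c)/t$. There are at most $e^{Kx}$ tiny children, so their total weight is $\lesssim e^{-Kx}\omega(c)$. Together with Lemma \ref{boxes}(d), this yields
\begin{equation}\label{exc}
\sum_{c'\text{ exceptional child of }c}\omega(c')\lesssim\eta_k\,\omega(c)\qquad\text{if }|\kappa(x)-k|\le1.
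\end{equation}

\emph{Step 2: regular runs.} Put $k=\kappa(x(c))$. Let $\mathcal R_j(c)$ consist of the cells reached from $c$ by $j$ regular steps, and let $\mathcal R(c)=\bigcup_{j\ge0}\mathcal R_j(c)$. Take $c'\in\mathcal R_j(c)$, and let $x_0,\ldots,x_j$ be the values of $x(\cdot)$ along the run. By Lemma \ref{tower},
\begin{equation}\label{level}
|\kappa(x_j)-k-j|\le1.
\end{equation}
For $j\ge1$ we have $x_0+\cdots+x_{j-1}\le2x_{j-1}\le(4/\alpha)\log x_j$. So \eqref{grow} gives $\sigma(c')\le\sigma(c)x_j^{12K/\alpha}$. Moreover $x_j<e_{k+j+1}$ and $e_{k-1}\le\sigma(c)$. With Lemma \ref{G} we obtain
\begin{equation}\label{run1}
G(\sigma(c'))\lesssim\max\{G(\sigma(c)),G(e_{k+j-1})\}\le\frac{G(\sigma(c))}{\theta_k\cdots\theta_{k+j-1}}.
\end{equation}
By \eqref{level}, Lemma \ref{boxes}(b) and \eqref{dist}, the children of $c'$ have total area at most $\theta_{k+j}(1+C\eta_{k+j})|c'|$. Hence the quantity
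\[
|c'|\prod_{i=k}^{k+j-1}\frac1{\theta_i(1+C\eta_i)}
\]
does not increase when a cell is replaced by its regular children. Its sum over any antichain in $\mathcal R(c)$ is therefore at most $|c|$. Using \eqref{run1} and $\sum\eta_i<\infty$, we conclude that
\begin{equation}\label{run2}
\sum_{c'\in\mathcal A}\omega(c')\le C_1\omega(c)\qquad\text{for every antichain }\mathcal A\subset\mathcal R(c).
\end{equation}

\emph{Step 3: interruptions.} Let $\mathcal E$ consist of the root and of all cells whose last step is exceptional. Every cell lies in $\mathcal R(c)$ for exactly one $c\in\mathcal E$. By \eqref{exc}, \eqref{level} and \eqref{run2}, the exceptional children of the members of $\mathcal R(c)$ have total weight at most
\[
CC_1\,\omega(c)\sum_{i\ge\kappa(X)}\eta_i.
\]
We choose $X$ so large that this is at most $\omega(c)/2$. Induction on the number of exceptional steps then gives $\sum_{c\in\mathcal E}\omega(c)\le2\omega(Q_0)$.

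The first assertion now follows from \eqref{run2}. For the second, note that $x(c')^{-1/2}\le\eta_{k+j}$ for $c'\in\mathcal R_j(c)$, by \eqref{shift} and \eqref{level}. Apply \eqref{run2} to each $\mathcal R_j(c)$, and sum over $j$ and over $c\in\mathcal E$.
\end{proof}

Let $\eps$ be small. Call a cell \emph{coarse} if it and all its ancestors satisfy
\[
\sigma(c)e^{3Kx(c)}<1/\eps.
\]
The root is coarse for small $\eps$. Call a cell \emph{terminal} if its parent is coarse but it is not. By \eqref{diam}, every infinite branch of the tree contains a terminal cell.

\begin{lemm}\label{cover}
With constants depending on $Q_0$ but not on $\eps$,
\[
\sum_{c\text{ coarse}}e^{Kx(c)}\lesssim\frac1{h(\eps)}\quad\text{and}\quad N\Big(\bigcup_{c\text{ terminal}}c,\ \eps\Big)\lesssim\frac1{h(\eps)}.
\]
\end{lemm}

\begin{proof}
Let $c$ be coarse, and write $\sigma=\sigma(c)$ and $x=x(c)$. Since $h$ is increasing and $\sigma^{-2}\le|c|$, Lemma \ref{G} gives
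\[
h(\eps)\le h(\sigma^{-1}e^{-3Kx})\lesssim e^{-6Kx}\omega(c).
\]
So the first claim follows from the second estimate in Lemma \ref{weights}. By Lemma \ref{boxes}(a), it also bounds the number of terminal cells.

A terminal cell satisfies $1/\eps\le\sigma(c)e^{3K\sigma(c)}$, and hence $G(1/\eps)\lesssim G(\sigma(c))$. The terminal cells form an antichain. By Lemma \ref{weights}, their total area is thus $\lesssim1/G(1/\eps)$. Finally, $N(c,\eps)\lesssim1+|c|/\eps^2$ by \eqref{diam}. Summing over the terminal cells gives the second claim.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}

Let $\J_X$ be the set of points $z$ such that $F^n(z)$ is defined and $\Re F^n(z)\ge X$ for all $n\ge0$. The orbit of a point of $\J_X\cap Q_0$ determines an infinite branch of cells containing that point. By Lemma \ref{cover}, $\J_X\cap Q_0$ has bounded content.

Every point of $I(f)$ is mapped into $\exp\J_X$ by some iterate. The iterates have only countably many critical points, and near all other points they have Lipschitz inverses. Hence $I(f)$ is contained in a countable union of sets of bounded content. By \eqref{content}, its $\Hm^{\tilde h}$-measure is zero if $L(\tilde h)=0$ and $\sigma$-finite if $L(\tilde h)<\infty$.

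If $L(\tilde h)>0$, then $\Hm^{\tilde h}(I(f))>0$ by Section 3. If $L(\tilde h)=\infty$, then every set of finite $\Hm^{\tilde h}$-measure is $\Hm^h$-null. So $I(f)$ is not a countable union of such sets.\qed

\subsection{Proof of Theorem \ref{main2}}

Let $f$ be hyperbolic. Then $P=\overline{\bigcup_{n\ge0}f^n(S(f))}$ is a non-empty compact subset of the Fatou set, and the Fatou set is a union of attracting basins; see \cite[Section 2]{BFR}. Put
\[
Y=\J(f)\cap\overline{D(0,e^X)},
\]
and choose $0<\delta<1$ with $\dist(P,\J(f))>4\delta$. Cover $Y$ by finitely many disks $B_i=D(w_i,\delta)$ with $w_i\in Y$.

Let $\Psi$ be the family of all branches $g$ of $f^{-n}$, $n\ge0$, on the disks $D(w_i,4\delta)$ such that $g(B_i)\cap Y\ne\emptyset$. For $g\in\Psi$ put $d(g)=|g'(w_i)|$ and $Y_g=g(Y\cap B_i)$. The next lemma is a classical area argument, valid for every hyperbolic $f\in\B$.

\begin{lemm}\label{poincare}
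$\sum_{g\in\Psi}d(g)^2<\infty$.
\end{lemm}

\begin{proof}
The image of $g$ misses $P$. By Koebe's theorems, it contains a disk centred in $Y$ of radius comparable to $\delta d(g)$. Hence the numbers $d(g)$ are bounded, and the sets $g(B_i)$ lie in a fixed bounded set.

Each $B_i$ contains a non-periodic point of an attracting basin. It therefore contains a disk $\Delta_i$ with $f^n(\Delta_i)\cap\Delta_i=\emptyset$ for all $n\ge1$. For fixed $i$, the sets $g(\Delta_i)$ are pairwise disjoint and have area comparable to $d(g)^2|\Delta_i|$. The lemma follows.
\end{proof}

For a box $Q_0$, let $E(\eps)$ consist of $\J_X\cap Q_0$ together with all $z\in Q_0$ such that, for some $n\ge0$,
\[
\Re F^j(z)\ge X\ \ (0\le j\le n),\qquad f^{n+1}(e^z)\in Y,\qquad|(f^{n+1}\circ\exp)'(z)|\ge1/\eps.
\]

\begin{lemm}\label{excursion}
$N(E(\eps),\eps)=O(1/h(\eps))$ as $\eps\to0$.
\end{lemm}

\begin{proof}
By Lemma \ref{cover}, we need only consider points $z$ of the second kind whose cell $c$ of generation $n$ is coarse. Let $Q$ be the last box of $c$, and put $x=x(c)$, $\zeta=F^n(z)\in Q$ and $w=f(e^\zeta)$. Choose $i$ with $w\in B_i$. Let $g$ be the branch of $f^{-1}$ on $D(w_i,4\delta)$ with $g(w)=e^\zeta$, and put $\tau=|g'(w)|/|e^\zeta|$.

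The condition on the derivative says that $\tau|\psi_c'(\zeta)|\le\eps$. Since $|\psi_c'(\zeta)|\gtrsim1/(\sigma(c)\sqrt x)$ and $c$ is coarse, we get $\tau\lesssim\sqrt x\,e^{-3Kx}$. By Koebe's theorem, $|g(w_i)/e^\zeta-1|\lesssim\tau$. So there is $\zeta'\in Q^*$ with $f(e^{\zeta'})=w_i$ and $|\zeta'-\zeta|\lesssim\tau$. It follows that $|z-\psi_c(\zeta')|\lesssim\eps$.

By Jensen's formula, the equation $f(e^{\zeta'})=w_i$ has $O(e^{Kx})$ solutions in $Q^*$. The first estimate in Lemma \ref{cover} completes the proof.
\end{proof}

We now show that $Y$ has bounded content. Fix $0<\delta_1<1/2$, to be chosen below. For small $\eps$ put
\[
Y_1=\bigcup_{\sqrt\eps\le d(g)\le\delta_1}Y_g\quad\text{and}\quad Y_2=Y\setminus Y_1.
\]

Let $z\in Y_2$. For each $n$ with $f^n(z)\in Y$, choose $g_n\in\Psi$ that maps $f^n(z)\in B_i$ to $z$. We have $d(g_0)=1$. By Lemma \ref{poincare}, there is a last $n$ with $d(g_n)>\delta_1$, and this $n$ is bounded independently of $z$ and $\eps$.

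If the orbit visits $Y$ again, let $n'$ be the time of the next visit. Then $d(g_{n'})<\sqrt\eps$, since $z\notin Y_1$. As $f'$ is bounded on $Y$, we have $n'\ge n+2$ for small $\eps$. Whether or not there is such a visit, it follows that $f^{n+1}(z)=e^\zeta$, where $\zeta$ lies in the set $E(C\sqrt\eps)$ of one of finitely many boxes. Here $C$ and the boxes do not depend on $z$ or $\eps$.

The map $f^{n+1}$ has no critical point on the compact set $Y$, so it is locally bilipschitz there. Lemma \ref{excursion} now gives $N(Y_2,\sqrt\eps)=O(1/h(\sqrt\eps))$. Hence, by Lemma \ref{G},
\[
N(Y_2,\eps)=O\Big(\frac1{\eps\,h(\sqrt\eps)}\Big)=O\Big(\frac1{h(\eps)}\Big).
\]

For $Y_1$ we use Koebe's theorem, which gives $N(Y_g,\eps)\lesssim N(Y,\eps/d(g))$. If $d(g)\ge\sqrt\eps$, then also $h(\eps)\lesssim d(g)^2h(\eps/d(g))$ by Lemma \ref{G}. Therefore $b(\eps)=h(\eps)N(Y,\eps)$ satisfies
\[
b(\eps)\le C_2+C_3\sum_{d(g)\le\delta_1}d(g)^2\ \sup_{2\eps\le t\le\sqrt\eps}b(t)
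\]
for small $\eps$. Here $C_2$ depends on $\delta_1$, but $C_3$ does not. By Lemma \ref{poincare}, we can choose $\delta_1$ so that the factor in front of the supremum is at most $1/2$. Induction over dyadic ranges of $\eps$ then shows that $b$ is bounded.

Since $X$ may be arbitrarily large, $\J(f)\cap U$ has bounded content. This gives the upper bounds in the theorem, by \eqref{content}. The lower bounds follow from $\Hm^h(\J(f)\cap U)>0$. For the neighbourhoods we use that the $\eps$-neighbourhood of a bounded set $A$ has area comparable to $\eps^2N(A,\eps)$.

Finally, let $z\in\J(f)\setminus I(f)$. For all large integers $X$, the point $z$ lies in $Y_g$ for infinitely many $g\in\Psi$. Since $h(ct)/h(t)\to c^2$, we have $\Hm^h(Y_g)\lesssim d(g)^2\Hm^h(Y)$. Lemma \ref{poincare} and the Borel--Cantelli lemma give $\Hm^h(\J(f)\setminus I(f))=0$.\qed

\section{Lebesgue measure}

\subsection{Preparations}

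In this section $f\in\B$ is arbitrary, and $\tilde f$ is as in Theorem \ref{main3}. By Rempe's rigidity theorem (\cite{Re}; see \cite[Corollary 2.2]{RS}), there is a quasiconformal map of the plane that conjugates $f$ to $\tilde f$ on the set of points of $\J(f)$ whose orbits stay outside a large disk. The same holds with $f$ and $\tilde f$ interchanged. Quasiconformal maps preserve null sets, so $I(f)$ has positive area if and only if $I(\tilde f)$ does.

The function $\tilde f$ is hyperbolic. Its Fatou set is the basin of a fixed point, and this basin contains $D(0,e)$. Hence $\J(\tilde f)$ is the set of points whose orbits stay in $\{|z|>1\}$. By Lemma \ref{poincare} and the Borel--Cantelli lemma, $\J(\tilde f)\setminus I(\tilde f)$ has zero area. It remains to decide when $\J(\tilde f)$ has positive area.

Let $F:\T\to H=\{\Re w>0\}$ be the logarithmic transform of $\tilde f$. Note that $\T\subset\{\Re z>1\}$. We work on the cylinder $\mathcal C=H/2\pi i\mathbb Z$, with coordinates $x+iy$, and integrals are with respect to area. For a function $\chi$ on $\mathcal C$ put
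\[
V\chi=1_\T\cdot(\chi\circ F)\quad\text{and}\quad A\chi(x+iy)=\frac1{2\pi}\int_0^{2\pi}\chi(x+it)\,dt.
\]
For $p\in L^1(\mathcal C)$, let $\Lambda p$ be the density of the image under $F$ of $p1_\T\,dx\,dy$. Thus $\int(\Lambda p)\chi=\int p\,V\chi$.

For a holomorphic function $k$ on $H$ with $\int_H|k|^2<\infty$, put
\[
p_k(w)=\sum_{m\in\mathbb Z}|k(w+2\pi im)|^2.
\]
Let $\mathcal P$ be the closed convex cone in $L^1(\mathcal C)$ generated by these functions. We have $\Lambda p_k=\sum_\varphi p_{(k\circ\varphi)\varphi'}$, where $\varphi$ runs through the inverse branches of $F$. Hence $\Lambda\mathcal P\subset\mathcal P$. The cone is invariant under vertical translations, so also $A\mathcal P\subset\mathcal P$.

\begin{lemm}\label{fourier}
For all $p\in\mathcal P$ we have $\int_{\{x\ge1\}}|p-Ap|\le4\int_{\{x<1\}}p$.
\end{lemm}

\begin{proof}
It suffices to treat $p=p_k$. By the Paley--Wiener theorem, $k(w)=\int_0^\infty\hat k(s)e^{-sw}ds$. For $m\ge0$, Plancherel's theorem shows that the $m$-th Fourier coefficient of $y\mapsto p(x+iy)$ is
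\[
c_m(x)=\frac1{2\pi}\int_{\mathbb R}|k(x+iy)|^2e^{-imy}dy=\int_0^\infty\hat k(s)\overline{\hat k(s+m)}\,e^{-(2s+m)x}ds.
\]
Also $c_{-m}=\overline{c_m}$. The Cauchy--Schwarz inequality gives
\[
|c_m(x)|\le e^{-|m|(x-1/2)}c_0(1/2)\qquad\text{for }x\ge1/2.
\]
Hence
\[
\int_{\{x\ge1\}}|p-Ap|\le4\pi c_0(1/2)\sum_{m\ge1}\frac{e^{-m/2}}m\le4\pi c_0(1/2).
\]
Since $c_0$ is decreasing, $\int_{\{x<1\}}p=2\pi\int_0^1c_0\ge\pi c_0(1/2)$.
\end{proof}

The region $\{x<1\}$ lies outside $\T$. So the lemma bounds the error made by randomizing the argument in terms of the mass that is lost in the next step.

\subsection{Proof of Theorem \ref{main3}}

Put $s_n=V^n1$ and $v_n=(AV)^n1$. These sequences decrease to limits $s$ and $v$. Here $s(z)$ is the indicator of the event $e^z\in\J(\tilde f)$. The number $v(x)$ is the probability that the walk with $r_0=e^x$ stays above $1$ forever.

Let $p\in\mathcal P$ and $0\le\chi\le1$. The function $V\chi$ vanishes on $\{x<1\}$. So Lemma \ref{fourier} gives
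\begin{equation}\label{step}
\Big|\int p\,(V\chi-AV\chi)\Big|=\Big|\int(p-Ap)V\chi\Big|\le4\int_{\{x<1\}}p.
\end{equation}

First put $p_j=\Lambda^jp\in\mathcal P$. Then $\int_{\{x<1\}}p_j\le\int p_j-\int p_{j+1}$. By \eqref{step} with $\chi=v_{n-j-1}$,
\[
\Big|\int p_{j+1}v_{n-j-1}-\int p_jv_{n-j}\Big|\le4\Big(\int p_j-\int p_{j+1}\Big).
\]
Sum this over $0\le j<n$ and use $\int p_n=\int ps_n$. We get
\[
\Big|\int ps_n-\int pv_n\Big|\le4\int p(1-s_n).
\]

Next put $q_j=(\Lambda A)^jp\in\mathcal P$. Since $Aq_j$ and $q_j$ have the same mass in $\{x<1\}$, we again have $\int_{\{x<1\}}q_j\le\int q_j-\int q_{j+1}$. By \eqref{step} with $\chi=s_{n-j-1}$,
\[
\Big|\int q_{j+1}s_{n-j-1}-\int q_js_{n-j}\Big|\le4\Big(\int q_j-\int q_{j+1}\Big).
\]
As $\int q_n=\int pv_n$, summation gives
\[
\Big|\int pv_n-\int ps_n\Big|\le4\int p(1-v_n).
\]
Letting $n\to\infty$ in the two estimates, we obtain
\begin{equation}\label{compare}
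\frac15\int p(1-s)\le\int p(1-v)\le5\int p(1-s)\qquad\text{for all }p\in\mathcal P.
\end{equation}

Now take $p=p_k$ with $k(w)=(w+1)^{-2}$, so that $p>0$ everywhere. Suppose that $s=1$ on a set of positive area. Since $Vs=s$, we have
\[
\int p_n\ge\int ps>0\quad\text{and}\quad\int p_n(1-s)=\int p(s_n-s)\to0.
\]
Applying \eqref{compare} to $p_n$ shows that $\int p_nv>0$ for large $n$. So $v(x)>0$ for some $x$.

Conversely, suppose that $v(x_0)>0$. An entire function of constant modulus on a circle about $0$ is a monomial. So the real analytic function $\tau\mapsto|\tilde f(e^{x_0+i\tau})|^2$ is not constant, and $r_1$ has an absolutely continuous distribution. Hence $v>0$ on a set of positive measure. Since $AVv=v$, we have
\[
\int q_n\ge\int pv>0\quad\text{and}\quad\int q_n(1-v)=\int p(v_n-v)\to0.
\]
Applying \eqref{compare} to $q_n$ shows that $\int q_ns>0$ for large $n$. Thus $\J(\tilde f)$ has positive area.\qed

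\begin{thebibliography}{99}
\bibitem{AB} M. Aspenberg and W. Bergweiler, Entire functions with Julia sets of positive measure, \emph{Math. Ann.} 352 (2012), 27--54.
\bibitem{Ba} K. Bara\'nski, Hausdorff dimension of hairs and ends for entire maps of finite order, \emph{Math. Proc. Cambridge Philos. Soc.} 145 (2008), 719--737.
\bibitem{Be} W. Bergweiler, Lebesgue measure of Julia sets and escaping sets of certain entire functions, \emph{Fund. Math.} 242 (2018), 281--301.
\bibitem{BFR} W. Bergweiler, N. Fagella and L. Rempe-Gillen, Hyperbolic entire functions with bounded Fatou components, \emph{Comment. Math. Helv.} 90 (2015), 799--829.
\bibitem{BP} W. Bergweiler and J. Peter, Escape rate and Hausdorff measure for entire functions, \emph{Math. Z.} 274 (2013), 551--572.
\bibitem{BR} W. Bergweiler and L. Rempe, The escaping set in transcendental dynamics, arXiv:2507.11370.
\bibitem{BW} W. Bergweiler and J. Wang, Hausdorff measure of hairs without endpoints in the exponential family, arXiv:1502.01961.
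\bibitem{Cui} W. Cui, Lebesgue measure of escaping sets of entire functions, \emph{Ergodic Theory Dynam. Systems} 40 (2020), 89--116.
\bibitem{Ding} J. Ding, On the Hausdorff measure of the Julia set and the escaping set of entire functions with regularly growing maximum modulus, \emph{Ann. Acad. Sci. Fenn. Math.} 42 (2017), 325--337.
\bibitem{EL} A. E. Eremenko and M. Yu. Lyubich, Dynamical properties of some classes of entire functions, \emph{Ann. Inst. Fourier} 42 (1992), 989--1020.
\bibitem{McM} C. McMullen, Area and Hausdorff dimension of Julia sets of entire functions, \emph{Trans. Amer. Math. Soc.} 300 (1987), 329--342.
\bibitem{P1} J. Peter, Hausdorff measure of Julia sets in the exponential family, \emph{J. London Math. Soc.} 82 (2010), 229--255.
\bibitem{P2} J. Peter, Hausdorff measure of escaping and Julia sets for bounded type functions of finite order, arXiv:1102.4933.
\bibitem{Re} L. Rempe, Rigidity of escaping dynamics for transcendental entire functions, \emph{Acta Math.} 203 (2009), 235--267.
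\bibitem{RS} L. Rempe and G. M. Stallard, Hausdorff dimensions of escaping sets of transcendental entire functions, \emph{Proc. Amer. Math. Soc.} 138 (2010), 1657--1665.
\bibitem{Sch} H. Schubert, \emph{\"Uber die Hausdorff-Dimension der Juliamenge von Funktionen endlicher Ordnung}, Dissertation, Universit\"at Kiel, 2007.
\bibitem{UZ} M. Urba\'nski and A. Zdunik, The finer geometry and dynamics of the hyperbolic exponential family, \emph{Michigan Math. J.} 51 (2003), 227--250.
\end{thebibliography}

\end{document}
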